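\documentclass[runningheads]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,boxedminipage}
\newtheorem{open}{Open Problem}
\newcommand{\problemdef}[3]{\begin{center}\begin{boxedminipage}{.99\textwidth}
\textsc{#1}\\[2pt]\begin{tabular}{r p{0.8\textwidth}}
\textit{Instance:} & #2\\ \textit{Task:} & #3
\end{tabular}\end{boxedminipage}\end{center}}
\newcommand{\NP}{{\sf NP}}
\newcommand{\Ok}{\mathcal{O}_k}

\title{Independent Set and Feedback Vertex Set\\ for Graphs with Few Anticomplete Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Graphs with Few Anticomplete Cycles}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
A graph is $\Ok$-free if it does not have $k$ disjoint cycles with no edges between them. Bonamy et al.\ gave quasi-polynomial-time algorithms for {\sc Independent Set} and {\sc $3$-Colouring} on $\Ok$-free graphs, and conjectured that {\sc Independent Set} is polynomial-time solvable for every fixed~$k$. We prove this conjecture, even with vertex weights. We also give polynomial-time algorithms for {\sc Weighted Feedback Vertex Set} and {\sc List $3$-Colouring} on $\Ok$-free graphs. All three algorithms follow from one dichotomy: the independent sets of the graphs in a hereditary class can be covered by polynomially many induced subgraphs without large bicliques if and only if the class excludes $tK_t$ and $tK_{t,t}$ for some~$t$.
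\end{abstract}

\section{Introduction}\label{s-intro}

Many graph problems ask for a large induced subgraph with few edges. A set of vertices is {\it independent} if it induces a graph with no edges at all, and it is a {\it feedback vertex set} if its complement induces a forest. We consider the following two problems.

\problemdef{Weighted Independent Set}{a graph $G=(V,E)$ and a weighting $w:V\to\mathbb{Q}^+$.}{find an independent set of maximum weight.}

\problemdef{Weighted Feedback Vertex Set}{a graph $G=(V,E)$ and a weighting $w:V\to\mathbb{Q}^+$.}{find a feedback vertex set of minimum weight.}

\noindent
We drop the word ``weighted'' if $w\equiv 1$. Our third problem asks for a partition into independent sets. It is called {\sc $3$-Colouring} if every list is $\{1,2,3\}$.

\problemdef{List $3$-Colouring}{a graph $G$ and a list $L(v)\subseteq\{1,2,3\}$ for each vertex $v$.}{decide if each vertex can be given a colour from its list so that adjacent vertices get different colours.}

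\noindent
All three problems are \NP-hard. Hence, they have been studied for {\it hereditary} graph classes, which are the classes closed under taking induced subgraphs. A graph is {\it $H$-free} if none of its induced subgraphs is isomorphic to~$H$, and $kH$ denotes the disjoint union of $k$ copies of~$H$. Two vertex sets are {\it anticomplete} if they are disjoint and no edge joins them.

One natural restriction is to forbid many pairwise anticomplete copies of some structure. The classical example is an edge: for fixed $k$, a $kK_2$-free graph has polynomially many maximal independent sets~\cite{Al91,BY89,Fa89}. This fails for larger structures, but sometimes the independent sets can still be {\it covered} by polynomially many simple induced subgraphs. This approach was used for $2P_3$-free graphs~\cite{LM12} and for $kK_{1,3}$-free graphs~\cite{BM18}. For every graph~$H$, Galby et al.~\cite{GLMN26} reduced {\sc Weighted Independent Set} on $n$-vertex $kH$-free graphs to $n^{O(\log n)}$ instances that are $H$-free.

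In this paper the structure is a cycle. A graph is {\it $\Ok$-free} if it has no $k$ pairwise anticomplete cycles. These graphs can be recognized in polynomial time~\cite{NSS24}. They include all $kK_2$-free graphs and all graphs with a feedback vertex set of size less than~$k$. We call a graph {\it $s$-sparse} if it does not contain the complete bipartite graph $K_{s,s}$ as a subgraph, induced or not. The following is known.

\begin{theorem}[Bonamy et al.~\cite{BBD24}]\label{t-known}
Let $k,s\geq 1$ be fixed.
\begin{itemize}
\item[(i)] Every $s$-sparse $\Ok$-free graph on $n$ vertices has a feedback vertex set of size $O(\log n)$.
\item[(ii)] {\sc Independent Set} and {\sc $3$-Colouring} are solvable in quasi-polynomial time on $\Ok$-free graphs.
\end{itemize}
\end{theorem}

\noindent
The algorithm for {\sc Independent Set} was later extended to a larger class~\cite{BDGTW23}, and there is a quasi-polynomial-time approximation scheme for graphs with few anticomplete long induced cycles~\cite{BCMPR26}. To our knowledge, the running times in~(ii) have not been made polynomial. Bonamy et al.~\cite{BBD24} conjectured that the next question has a positive answer.

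\begin{open}\label{o-1}
Is {\sc Independent Set} polynomial-time solvable on $\Ok$-free graphs for every fixed $k$?
\end{open}

\subsection{Our Results}\label{s-ours}

We solve Open Problem~\ref{o-1} in the following stronger form.

\begin{theorem}\label{t-main}
For every $k\geq 1$, {\sc Weighted Independent Set}, {\sc Weighted Feedback Vertex Set} and {\sc List $3$-Colouring} are polynomial-time solvable on $\Ok$-free graphs.
\end{theorem}

\noindent
An {\it $s$-biclique} of a graph $G$ is the vertex set of a subgraph isomorphic to $K_{s,s}$, not necessarily induced. Let $\pi_s(G)$ be the largest number of pairwise anticomplete $s$-bicliques in~$G$. As $K_{2,2}$ is a cycle, $\pi_2(G)<k$ if $G$ is $\Ok$-free. A vertex set is {\it $s$-sparse} if it induces an $s$-sparse graph. A family of sets {\it covers} a set $F$ if one of its members contains~$F$. In Section~\ref{s-ind} we prove our main structural result.

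\begin{theorem}\label{t-cover}
Let $s\geq 1$ and $k\geq 0$ be fixed. For a graph $G$ with $\pi_s(G)\leq k$, it is possible to compute in polynomial time a family of $s$-sparse sets that covers every independent set of~$G$.
\end{theorem}

\noindent
In particular, the family has polynomial size. The case $s=1$ is the classical result for $kK_2$-free graphs. In Section~\ref{s-app} we extend Theorem~\ref{t-cover} to degenerate induced subgraphs and deduce Theorem~\ref{t-main}. We also show that Theorem~\ref{t-cover} accounts for every hereditary class with small covers of this kind.

\begin{theorem}\label{t-dicho}
Let $\mathcal G$ be a hereditary graph class. If $\mathcal G$ contains neither $tK_t$ nor $tK_{t,t}$ for some $t$, then for some $s$, the independent sets of each graph in $\mathcal G$ are covered by polynomially many $s$-sparse sets. Otherwise, for every $s$, infinitely many graphs in $\mathcal G$ require exponentially many $s$-sparse sets.
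\end{theorem}

\noindent
Our starting point is an idea of Paesani, Paulusma and Rz\k{a}\.{z}ewski~\cite{PPR22}, who used it for {\sc Subset Feedback Vertex Set}. Suppose that a copy of one part of a forbidden disconnected graph has few neighbours {\it in the solution}. Then the copy and these neighbours can be guessed, and the rest of the solution lies in a graph from a simpler class. If there is no such copy, then the solution is very restricted.

A single biclique is not enough for our purposes. We apply the idea to a bounded list of bicliques, and count only those vertices of the solution that have a neighbour in {\it each} of them. If some list has few such vertices, then we guess it and use induction on~$k$. Otherwise we call the solution {\it tight}. Our main new observation is that a {\it minimal} tight subset of the solution can still be covered by the first method. A sparse set that contains this subset yields new constraints on the {\it whole} solution, and only polynomially many maximal sets satisfy these constraints.

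We end with some open questions in Section~\ref{s-con}.

\section{Preliminaries}\label{s-pre}

Let $G=(V,E)$ be a graph, and let $\omega(G)$ be the size of its largest clique. For $S\subseteq V$, we write $G[S]$ for the subgraph induced by $S$, and $G-S$ for $G[V\setminus S]$. We let $N(S)$ be the set of vertices with at least one neighbour in~$S$, and we write $N(v)=N(\{v\})$. Note that $N(S)$ may intersect~$S$. In particular, $Q\subseteq N(Q)$ for every biclique~$Q$. We let $C(S)$ be the set of {\it common neighbours} of $S$, that is, the vertices adjacent to every vertex of~$S$.

A {\it transversal} of some pairwise disjoint sets consists of exactly one element from each of them. Sets $B_1,\ldots,B_p$ form a {\it sunflower} with {\it kernel} $K$ if they all contain $K$ and the {\it petals} $B_i\setminus K$ are pairwise disjoint.

\begin{lemma}[Erd\H{o}s and Rado~\cite{ER60}]\label{l-sun}
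For all $a,p$ there is an $\ell$ such that among any $\ell$ sets of size at most $a$, not necessarily distinct, some $p$ form a sunflower.
\end{lemma}

Let $\mathcal R$ be a family of subsets of a finite set $\Omega$. The {\it traces} of $\mathcal R$ on $U\subseteq\Omega$ are the sets $R\cap U$ with $R\in\mathcal R$. The set $U$ is {\it shattered} if all its subsets are traces. The {\it VC-dimension} of $\mathcal R$ is the largest size of a shattered set.

\begin{lemma}[Sauer~\cite{Sa72}]\label{l-sauer}
A family of VC-dimension at most $d$ has at most $(|U|+1)^d$ traces on any set $U$.
\end{lemma}

\begin{lemma}[Vapnik and Chervonenkis~\cite{VC71}]\label{l-approx}
For all $d$ and $\varepsilon>0$ there is an $m\geq 1$ with the following property. If $\mathcal R$ has VC-dimension at most $d$ and $\mu$ is a probability distribution on $\Omega$, then there are $t_1,\ldots,t_m\in\Omega$, not necessarily distinct, such that for every $R\in\mathcal R$,
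\[\Bigl|\,\mu(R)-\tfrac1m|\{i : t_i\in R\}|\,\Bigr|\leq\varepsilon.\]
\end{lemma}

\section{Covering Independent Sets}\label{s-ind}

In this section we prove Theorem~\ref{t-cover}. We fix $s\geq 1$ and write ``biclique'' for ``$s$-biclique''. We can check in polynomial time if a set is $s$-sparse, and our algorithms discard every output set that is not. So a wrong guess does no harm.

\smallskip\noindent
{\bf Outline.} In Section~\ref{s-clique} we deal with graphs of bounded clique number. In Section~\ref{s-closed} we show how to list the maximal sets that satisfy a certain type of constraints. In Section~\ref{s-tight} we derive such constraints for tight independent sets. In Section~\ref{s-algo} we combine these steps by induction on~$k$.

\smallskip\noindent
{\bf Remark.} The independent sets are exactly the $1$-sparse sets. We state Lemma~\ref{l-clique} for $r$-sparse sets, as we will need this in Section~\ref{s-app}.

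\subsection{Bounded Clique Number}\label{s-clique}

We first bound the VC-dimension of the neighbourhoods.

\begin{lemma}\label{l-vc}
For all $k,h$ there is a $d$ such that for every graph $G=(V,E)$ with $\pi_s(G)\leq k$ and $\omega(G)\leq h$, the family $\{N(v): v\in V\}$ has VC-dimension at most~$d$.
\end{lemma}

\begin{proof}
By Ramsey's theorem, there is a constant $p$ such that any $p$ vertices of $G$ include an independent set of size $(k+1)s$. By the same theorem, it suffices to show that no independent set $U$ of size $s2^p$ is shattered.

Suppose that $U$ is shattered. Partition $U$ into sets $U_A$ of size $s$, one for each $A\subseteq\{1,\ldots,p\}$. For $i=1,\ldots,p$, choose a vertex $w_i$ with $N(w_i)\cap U=\bigcup_{A\ni i}U_A$. These vertices are distinct, and they lie outside $U$ because $U$ is independent. By the choice of $p$, there are disjoint index sets $A_0,\ldots,A_k$ of size $s$ such that the vertices $w_i$ with $i\in A_0\cup\dots\cup A_k$ form an independent set. Then the $k+1$ sets $U_{A_j}\cup\{w_i: i\in A_j\}$ are pairwise anticomplete bicliques, a contradiction. \qed
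\end{proof}

In the next lemma we guess small sets that have few common neighbours in the solution, and delete their common neighbourhoods. The combination of linear programming duality and VC-dimension in the proof is standard; it was used in a related setting by Bousquet, Lagoutte and Thomass\'e~\cite{BLT14}.

\begin{lemma}\label{l-clique}
For all $k,h$ and $r\geq 1$ there is a constant $c$ with the following property. For a graph $G=(V,E)$ with $\pi_s(G)\leq k$ and $\omega(G)\leq h$, it is possible to compute in polynomial time a family $\mathcal X$ of $s$-sparse sets such that every $r$-sparse set $F$ satisfies $|F\setminus X|\leq c$ for some $X\in\mathcal X$.
\end{lemma}

\begin{proof}
If $G$ has no biclique, we take $\mathcal X=\{V\}$. So assume that it has one, and thus that $k\geq 1$. Let $\gamma=1/(12s^2k^2)$ and $p=\lceil 4r/\gamma\rceil$. Take $d$ from Lemma~\ref{l-vc}, and take $m$ from Lemma~\ref{l-approx} for $d$ and $\gamma/4$. Let $b=\max\{m,r\}$ and $\eta=\gamma 2^{-(m+p+2)}$.

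A set is {\it simple} if it consists of one vertex or equals $C(T)$ for a set $T$ with $1\leq |T|\leq b$. Fix an $r$-sparse set $F$, and let $\mathcal A$ be the family of simple sets that contain fewer than $p$ vertices of~$F$.

\medskip\noindent
{\bf Claim 1.} {\it For every probability distribution on the bicliques, some member of $\mathcal A$ intersects a random biclique with probability at least $\eta$.}

\smallskip\noindent
Choose a random biclique and then a uniformly random vertex in it. Let $\mu$ be the distribution of this vertex. It suffices to find $A\in\mathcal A$ with $\mu(A)\geq\eta$. As all singletons belong to $\mathcal A$, we may assume that $\mu(\{v\})<\gamma$ for every vertex~$v$.

Among any $k+1$ bicliques, some two are not anticomplete. By the union bound, two independently chosen bicliques fail to be anticomplete with probability at least $1/\binom{k+1}{2}\geq 1/k^2$. So two vertices chosen independently from $\mu$ are equal or adjacent with probability at least $1/(4s^2k^2)=3\gamma$. They are equal with probability less than $\gamma$, so they are adjacent with probability at least $2\gamma$. Hence the set
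\[D=\{v\in V:\mu(N(v))\geq\gamma\}\]
satisfies $\mu(D)\geq\gamma$. Let $F^*=\{x\in F:\mu(N(x))\geq\gamma/2\}$.

First suppose that $|F^*|\geq p$, and choose $P\subseteq F^*$ of size~$p$. A vertex chosen from $\mu$ has on average at least $p\gamma/2$ neighbours in~$P$. So with probability at least $\gamma/4$, it has at least $p\gamma/4\geq r$ neighbours in~$P$. Hence some $T\subseteq P$ of size $r$ satisfies $\mu(C(T))\geq 2^{-p}\gamma/4\geq\eta$. As $F$ is $r$-sparse, $|C(T)\cap F|<r\leq p$, and so $C(T)\in\mathcal A$.

Now suppose that $|F^*|<p$. Apply Lemma~\ref{l-approx} to $\mu$ and the neighbourhoods, with $\varepsilon=\gamma/4$, to obtain $t_1,\ldots,t_m$. Each $v\in D$ is adjacent to $t_i$ for at least $3\gamma m/4$ indices~$i$. Let $T_v$ be the set of these vertices $t_i$. Every $x\in C(T_v)$ is adjacent to $t_i$ for the same indices, so $\mu(N(x))\geq\gamma/2$. Thus $C(T_v)\cap F\subseteq F^*$, and $C(T_v)\in\mathcal A$. We have $v\in C(T_v)$, and there are at most $2^m$ different sets~$T_v$. So one of them satisfies $\mu(C(T_v))\geq 2^{-m}\mu(D)\geq\eta$. This proves Claim~1.

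\medskip\noindent
{\bf Claim 2.} {\it There is a constant $q$, depending only on $s,k,h,r$, such that the union of at most $q$ members of $\mathcal A$ intersects every biclique.}

\smallskip\noindent
For a biclique $Q$, let $R_Q=\{A\in\mathcal A: A\cap Q\neq\emptyset\}$. By Claim~1 and the minimax theorem for finite zero-sum games, there is a distribution $\lambda$ on $\mathcal A$ with $\lambda(R_Q)\geq\eta$ for every~$Q$.

Suppose that the sets $R_Q$ shatter a set of $a$ members of $\mathcal A$. These members are defined by a set $U$ of at most $ab$ vertices. For $v\notin U$, the set $N(v)\cap U$ determines which of them contain~$v$. As a biclique has $2s$ vertices, Lemma~\ref{l-sauer} gives
\[2^a\leq\bigl((ab+1)^d+ab\bigr)^{2s}.\]
So $a$ is bounded by a constant. We can therefore apply Lemma~\ref{l-approx} to $\lambda$ and the sets $R_Q$, with $\varepsilon=\eta/2$. We obtain a constant number of members of $\mathcal A$, at least one of which lies in each $R_Q$. This proves Claim~2.

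\medskip\noindent
The algorithm considers all choices of at most $q$ simple sets. It puts the complement $X$ of their union in $\mathcal X$ whenever $X$ is $s$-sparse. There are polynomially many choices. For the choice in Claim~2, the set $X$ is $s$-sparse and $|F\setminus X|\leq qp$. \qed
\end{proof}

For independent sets we can get rid of the exceptional vertices.

\begin{lemma}\label{l-exact}
Let $k,h$ be fixed. For a graph $G$ with $\pi_s(G)\leq k$ and $\omega(G)\leq h$, it is possible to compute in polynomial time a family of $s$-sparse sets that covers every independent set of~$G$.
\end{lemma}

\begin{proof}
Take $c$ and $\mathcal X$ from Lemma~\ref{l-clique} with $r=1$. For every $X\in\mathcal X$ and every independent set $Z$ of size at most $c$, output $(X\setminus N(Z))\cup Z$. The vertices of $Z$ have no neighbours in this set, so it is $s$-sparse. If $I$ is independent and $|I\setminus X|\leq c$, then the set obtained for $Z=I\setminus X$ contains~$I$. \qed
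\end{proof}

\subsection{Closed Families}\label{s-closed}

Let $\mathcal B$ be a family of subsets of a set $V$, each of size at most~$s$. A subset of $V$ is {\it $\mathcal B$-free} if it contains no member of $\mathcal B$. We call $\mathcal B$ {\it closed} if the following holds: whenever $s$ members of $\mathcal B$ form a sunflower with non-empty petals, the kernel or some transversal of the petals belongs to $\mathcal B$.

The bound in the next lemma can be deduced from a theorem of Yolov~\cite{Yo18}, who extended the result on $kK_2$-free graphs~\cite{Al91,BY89,Fa89} to hypergraphs. We give a direct proof along the lines of the argument for graphs.

\begin{lemma}\label{l-list}
For a closed family $\mathcal B$, it is possible to list all maximal $\mathcal B$-free subsets of $V$ in time polynomial in $|V|$.
\end{lemma}

\begin{proof}
We may assume that $\emptyset\notin\mathcal B$, as otherwise no set is $\mathcal B$-free. Fix a linear order on~$V$. We work recursively with pairs $(U,\mathcal C)$, where $U\subseteq V$ and $\mathcal C$ is a family of non-empty subsets of $U$ of size at most~$s$. We start with $(V,\mathcal B)$.

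A {\it step} from $(U,\mathcal C)$ is a triple $(A,u,v)$, where $A\in\mathcal C$ and $u,v$ are distinct elements of $A$ such that $A-u$ and $A-v$ are both $\mathcal C$-free. It leads to the pair $(U',\mathcal C')$, where $U'$ consists of the elements of $U\setminus A$ that precede $v$, and
\[\mathcal C'=\{B\setminus A : B\in\mathcal C,\ B\subseteq U'\cup A,\ \{u,v\}\not\subseteq B\}.\]
For every $S\subseteq U'$, this definition gives
\begin{equation}\label{e-step}
S\text{ is $\mathcal C'$-free}\iff S\cup(A-u)\text{ and }S\cup(A-v)\text{ are both $\mathcal C$-free}.
\end{equation}
In particular, $\emptyset\notin\mathcal C'$. To {\it scan} some elements means to go through them in order, adding each one to the current set if that set stays $\mathcal C$-free.

\medskip\noindent
{\bf Claim 1.} {\it Every maximal $\mathcal C$-free set $Y\subseteq U$ is obtained in one of two ways:
\begin{itemize}
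\item[(i)] from the empty set, by scanning $U$; or
\item[(ii)] from $S\cup(A-u)$, by scanning the elements of $U$ after $v$, where $(A,u,v)$ is a step and $S$ is a maximal $\mathcal C'$-free subset of $U'$.
\end{itemize}}

\noindent
If $Y\cap P$ is a maximal $\mathcal C$-free subset of $P$ for every initial segment $P$ of $U$, then (i) holds. Otherwise, let $P$ be the longest initial segment for which this fails. Then $P\neq U$. Let $v$ be the next element of $U$, and let $Y_0=Y\cap(P\cup\{v\})$. By the choice of $P$, the set $Y_0$ is a maximal $\mathcal C$-free subset of $P\cup\{v\}$, and scanning the elements after $v$ turns $Y_0$ into~$Y$.

Choose $u\in P\setminus Y$ such that $(Y\cap P)\cup\{u\}$ is $\mathcal C$-free. The set $Y_0\cup\{u\}$ contains some $A\in\mathcal C$, and $A$ must contain both $u$ and~$v$. Let $S=Y_0\setminus A$. The sets $S\cup(A-u)=Y_0$ and $S\cup(A-v)=(Y\cap P)\cup\{u\}$ are both $\mathcal C$-free. So $(A,u,v)$ is a step. By~(\ref{e-step}) and the maximality of $Y_0$, the set $S$ is a maximal $\mathcal C'$-free subset of~$U'$. This proves Claim~1.

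\medskip\noindent
{\bf Claim 2.} {\it The length of a sequence of steps from $(V,\mathcal B)$ is bounded in terms of $s$.}

\smallskip\noindent
Let $(A_i,u_i,v_i)$, for $i=1,\ldots,\ell$, be such a sequence. The sets $A_i$ are pairwise disjoint; let $W$ be their union. We call $\{u_i,v_i\}$ the $i$th {\it couple}, and we call its two elements {\it partners}. Starting with $S=\emptyset$ and applying~(\ref{e-step}) to the steps in reverse order, we find that
\begin{equation}\label{e-couple}
\text{every subset of $W$ that contains no couple is $\mathcal B$-free.}
\end{equation}
Tracing $A_i$ back through the definition of $\mathcal C'$, we find a set $B_i\in\mathcal B$ with $A_i\subseteq B_i\subseteq A_1\cup\dots\cup A_i$ that contains the $i$th couple and no other couple.

Let $B_i^*$ consist of $B_i$ and all partners of its elements, so $|B_i^*|\leq 2s$. Suppose that $\ell$ is large. By Lemma~\ref{l-sun}, some $(s+1)4^s$ of the sets $B_i^*$ form a sunflower, say with kernel~$K^*$. For $s+1$ of these indices, $B_i\cap K^*$ is the same set~$K$. The corresponding sets $B_i$ form a sunflower with kernel~$K$.

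As $K$ is contained in $B_i$ for two different indices, $K$ contains no couple. So all petals are non-empty, and $K\notin\mathcal B$ by~(\ref{e-couple}). The petals lie in the pairwise disjoint sets $B_i^*\setminus K^*$, each of which is closed under taking partners. So no transversal of $s$ of the petals contains a couple, and by~(\ref{e-couple}), none belongs to $\mathcal B$. This contradicts the assumption that $\mathcal B$ is closed, and proves Claim~2.

\medskip\noindent
Claim~1 gives a recursive algorithm, in which we keep only the maximal $\mathcal C$-free sets among those produced. Each pair has at most $s^2|\mathcal B|$ steps, and the depth of the recursion is constant by Claim~2. Hence the algorithm runs in polynomial time. \qed
\end{proof}

\subsection{Tight Sets}\label{s-tight}

We define constants by
\[m_s=s^{s+1},\qquad m_j=s\,m_{j+1}+s^{s+2}\quad(0\leq j<s),\qquad M=m_0+s^2(2s)^s.\]
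For a non-empty family $\mathcal Q$ of bicliques, let
\[N^\cap(\mathcal Q)=\bigcap_{Q\in\mathcal Q}N(Q)\]
be the set of vertices that have a neighbour in each member of $\mathcal Q$. An independent set $I$ is {\it tight} if $|I\cap N^\cap(\mathcal Q)|>M$ for every non-empty family $\mathcal Q$ of at most $M$ bicliques.

The next lemma is the main step of our proof. Note that $X$ only needs to contain a part of $I$, and that the algorithm does not know this part.

\begin{lemma}\label{l-tight}
Let $k$ be fixed. For a graph $G=(V,E)$ with $\pi_s(G)\leq k$ and an $s$-sparse set $X\subseteq V$, it is possible to compute in polynomial time a family of $s$-sparse sets that covers every independent set $I$ for which $I\cap X$ is tight.
\end{lemma}

\begin{proof}
Call a set of $s$ vertices of $G$ {\it rich} if it has at least $s^2$ common neighbours in~$X$. We construct a family $\mathcal B$ as follows. First we put all rich sets in $\mathcal B$. Then, for $j=s-1,\ldots,0$ in this order, we add every set $K$ of size $j$ that satisfies:
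\begin{quote}
$K$ is the kernel of a sunflower of $s$ members of $\mathcal B$ with non-empty petals, and no transversal of these petals is rich.
\end{quote}
The members of such a sunflower are larger than $K$, so they were added in earlier rounds. Hence the construction takes polynomial time, and the resulting family $\mathcal B$ is closed.

\medskip\noindent
{\bf Claim.} {\it For every $B\in\mathcal B$ of size $j$, there is a non-empty family $\mathcal Q$ of at most $m_j$ bicliques such that at most $m_j$ vertices of $X\cap N^\cap(\mathcal Q)$ have no neighbour in $B$.}

\smallskip\noindent
We use downward induction on~$j$. If $j=s$, then $B$ is rich. Choose pairwise disjoint sets $W_1,\ldots,W_s\subseteq X\cap C(B)$ of size $s$, and let $\mathcal Q$ consist of the $s$ bicliques $B\cup W_i$. A vertex of $N^\cap(\mathcal Q)$ with no neighbour in $B$ has a neighbour in each~$W_i$. So it is a common neighbour of one of the $s^s$ transversals of $W_1,\ldots,W_s$. Each transversal is a subset of the $s$-sparse set $X$, and thus has fewer than $s$ common neighbours in~$X$. This gives fewer than $s^{s+1}=m_s$ such vertices in~$X$.

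Now let $j<s$, and let $B_1,\ldots,B_s$ be the sunflower for which $B$ was added. Let $\mathcal Q_i$ be the family given by the induction hypothesis for $B_i$. Let $\mathcal Q=\mathcal Q_1\cup\dots\cup\mathcal Q_s$, so $|\mathcal Q|\leq s\,m_{j+1}\leq m_j$. All but at most $s\,m_{j+1}$ vertices of $X\cap N^\cap(\mathcal Q)$ have a neighbour in every~$B_i$. If such a vertex has no neighbour in the kernel $B$, then it is a common neighbour of a transversal of the petals. There are at most $s^s$ transversals. None of them is rich, so each has fewer than $s^2$ common neighbours in~$X$. In total, at most $s\,m_{j+1}+s^{s+2}=m_j$ vertices of $X\cap N^\cap(\mathcal Q)$ have no neighbour in~$B$. This proves the claim.

\medskip\noindent
Let $I$ be an independent set such that $I\cap X$ is tight. Consider $B\in\mathcal B$, and take $\mathcal Q$ from the claim. As $|\mathcal Q|\leq M$, more than $M$ vertices of $I$ lie in $X\cap N^\cap(\mathcal Q)$. By the claim, one of them has a neighbour in~$B$. As $I$ is independent, this means that $B\not\subseteq I$. We conclude that $I$ is $\mathcal B$-free, so $I$ is contained in a maximal $\mathcal B$-free set~$Y$.

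We now show that $\omega(G[Y])<2s^2$. Otherwise $Y$ contains $s$ pairwise disjoint bicliques. As $I\cap X$ is tight, more than $M\geq s^2(2s)^s$ vertices of $X$ have a neighbour in each of them. These bicliques have $(2s)^s$ transversals, so one transversal is rich. This is not possible, as $Y$ is $\mathcal B$-free.

The algorithm lists all maximal $\mathcal B$-free sets $Y$ by Lemma~\ref{l-list}. For each $Y$ with $\omega(G[Y])<2s^2$, it applies Lemma~\ref{l-exact} to $G[Y]$ and outputs the resulting sets. This takes polynomial time, and one of the output sets contains~$I$. \qed
\end{proof}

\subsection{The Algorithm}\label{s-algo}

\noindent{\it Proof of Theorem~\ref{t-cover}.}
We use induction on~$k$. If $G=(V,E)$ has no biclique, then we output $\{V\}$. This settles the case $k=0$. So let $k\geq 1$, and assume that $G$ has a biclique.

Call an independent set $I$ {\it loose} if $|I\cap N^\cap(\mathcal Q)|\leq M+1$ for some non-empty family $\mathcal Q$ of at most $M$ bicliques. Every independent set is loose or tight, and it may be both.

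We first compute a family $\mathcal X_1$ that covers all loose sets. For every biclique $Q$, the set $V\setminus N(Q)$ is anticomplete to $Q$, and so $\pi_s(G-N(Q))\leq k-1$. By induction, we can compute a family $\mathcal X_Q$ of $s$-sparse sets that covers every independent set of $G-N(Q)$. We now consider all choices of
\begin{itemize}
\item a non-empty family $\mathcal Q$ of at most $M$ bicliques;
\item a set $Z$ of at most $M+1$ vertices; and
\item a set $X_Q\in\mathcal X_Q$ for each $Q\in\mathcal Q$.
\end{itemize}
For each choice, let $U=Z\cup\bigcup_{Q\in\mathcal Q}X_Q$. An $s$-sparse set contains no clique of size $2s$, so $\omega(G[U])\leq M+1+M(2s-1)$. We apply Lemma~\ref{l-exact} to $G[U]$ and put the resulting sets in $\mathcal X_1$.

Suppose that $\mathcal Q$ shows that $I$ is loose. Take $Z=I\cap N^\cap(\mathcal Q)$, and for each $Q\in\mathcal Q$, take a set $X_Q$ that contains $I\setminus N(Q)$. Then $I\subseteq U$, so $\mathcal X_1$ covers~$I$.

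Next, we apply Lemma~\ref{l-tight} to every $X\in\mathcal X_1$, and we let $\mathcal X_2$ consist of all sets obtained. Let $I$ be tight, and let $I'$ be a minimal tight subset of~$I$. As $G$ has a biclique, $I'$ is non-empty. Choose $v\in I'$. The set $I'-v$ is not tight, so $I'$ is loose. Hence some $X\in\mathcal X_1$ contains~$I'$. Then $I\cap X$ contains $I'$ and is therefore tight. By Lemma~\ref{l-tight}, the family $\mathcal X_2$ covers~$I$.

We output $\mathcal X_1\cup\mathcal X_2$. We made polynomially many recursive calls, each with parameter $k-1$. As $M$ is a constant, the remaining work is polynomial in the size of their output. Hence, for fixed $s$ and $k$, the running time is polynomial. \qed

\section{The Applications}\label{s-app}

A graph is {\it $d$-degenerate} if each of its non-empty subgraphs has a vertex of degree at most~$d$. In particular, forests are $1$-degenerate.

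\begin{theorem}\label{t-deg}
For all $s,k,d$ there is a constant $s'$ with the following property. For a graph $G$ with $\pi_s(G)\leq k$, it is possible to compute in polynomial time a family of $s'$-sparse sets that covers every set $F$ for which $G[F]$ is $d$-degenerate.
\end{theorem}

\begin{proof}
Such a set $F$ is $(d+1)$-sparse, and it is the union of $d+1$ independent sets. We consider every union $U$ of at most $d+1$ members of the family from Theorem~\ref{t-cover}. One of these unions contains $F$, and each satisfies $\omega(G[U])\leq(d+1)(2s-1)$. We apply Lemma~\ref{l-clique} to $G[U]$ with $r=d+1$; let $c$ be its constant. For every set $X$ obtained and every set $Z$ of at most $c$ vertices, we output $X\cup Z$. These sets are $(s+c)$-sparse, and one of them contains~$F$. \qed
\end{proof}

We can now reduce our three problems to sparse graphs.

\begin{theorem}\label{t-reduce}
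For all $s,k$ there is a constant $s^*$ with the following property. On a graph $G$ with $\pi_s(G)\leq k$, each of {\sc Weighted Independent Set}, {\sc Weighted Feedback Vertex Set} and {\sc List $3$-Colouring} reduces in polynomial time to polynomially many instances of the same problem on $s^*$-sparse induced subgraphs of~$G$.
\end{theorem}

\begin{proof}
Let $\mathcal X$ be the family from Theorem~\ref{t-cover}. For {\sc Weighted Independent Set}, we solve the problem on $G[X]$ for each $X\in\mathcal X$ and return a heaviest solution. {\sc Weighted Feedback Vertex Set} is equivalent to finding an induced forest of maximum weight. We find such a forest in the same way, using the family from Theorem~\ref{t-deg} with $d=1$.

For {\sc List $3$-Colouring}, we consider all triples $(X_1,X_2,X_3)\in\mathcal X^3$. For each triple we set $L'(v)=\{i\in L(v): v\in X_i\}$. Colour classes are independent, so $G$ can be coloured from the lists $L$ if and only if it can be coloured from the lists $L'$ for some triple. We discard the triple if some list $L'(v)$ is empty or if two adjacent vertices have the same list of size~$1$. Let $W=\{v:|L'(v)|\geq 2\}$. Each vertex outside $W$ has only one possible colour, which we remove from the lists of its neighbours in~$W$. This leaves an equivalent instance on $G[W]$.

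We claim that $W$ is $3s$-sparse. Assign to each $v\in W$ a pair of colours $\{i,j\}$ with $v\in X_i\cap X_j$. If $G[W]$ contains $K_{3s,3s}$, then each side has $s$ vertices with the same pair. Any two pairs from $\{1,2,3\}$ share a colour, say~$i$. So $G[X_i]$ contains $K_{s,s}$, a contradiction. Hence we can take $s^*=\max\{s',3s\}$. \qed
\end{proof}

\noindent{\it Proof of Theorem~\ref{t-main}.}
An $\Ok$-free graph $G$ satisfies $\pi_2(G)\leq k-1$, and its induced subgraphs are $\Ok$-free. By Theorem~\ref{t-reduce}, we may therefore assume that $G$ is $s^*$-sparse for a constant~$s^*$. By Theorem~\ref{t-known}(i), $G$ has a feedback vertex set of size $O(\log n)$, where $n=|V(G)|$. We find such a set $Z$ with the polynomial-time $2$-approximation algorithm of~\cite{BBF99}. Adding $Z$ to every bag of a tree decomposition of $G-Z$ of width at most~$1$ gives a tree decomposition of $G$ of width $O(\log n)$.

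Given a tree decomposition of width $\tau$, each of the three problems can be solved in time $2^{O(\tau)}$ times a polynomial in the input size. For {\sc Weighted Independent Set} and {\sc List $3$-Colouring} this is standard dynamic programming. For {\sc Weighted Feedback Vertex Set} it follows from the rank-based approach of Bodlaender et al.~\cite{BCKN15}. As $\tau=O(\log n)$, the running time is polynomial. \qed

\medskip
Theorem~\ref{t-reduce} applies to other classes as well. For this we use the following observation.

\begin{lemma}\label{l-ramsey}
For every $t$ there is an $s$ such that every graph $G$ that is $tK_t$-free and $tK_{t,t}$-free satisfies $\pi_s(G)\leq 2t-2$.
\end{lemma}

\begin{proof}
By Ramsey's theorem, we can choose $s$ such that any $s$ vertices include a clique or an independent set of size~$t$. Then every $s$-biclique contains an induced $K_t$ or an induced $K_{t,t}$. Among $2t-1$ pairwise anticomplete $s$-bicliques, the same outcome would occur $t$ times. \qed
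\end{proof}

Let $H$ be a graph whose components are paths or subdivisions of $K_{1,3}$. For every $s$, {\sc Weighted Independent Set} is polynomial-time solvable on $s$-sparse $H$-free graphs~\cite{ACPR24}. Together with Lemma~\ref{l-ramsey} and Theorem~\ref{t-reduce}, this gives the following result.

\begin{corollary}\label{c-claw}
For every such graph $H$ and every $t$, {\sc Weighted Independent Set} is polynomial-time solvable on graphs that are $H$-free, $tK_t$-free and $tK_{t,t}$-free.
\end{corollary}

\noindent
Corollary~\ref{c-claw} is incomparable with a recent algorithm of Chudnovsky and Rz\k{a}\.{z}ewski~\cite{CR26} for graphs that are $H$-free and $K_{t,t}$-free. It remains to prove our dichotomy.

\medskip
\noindent{\it Proof of Theorem~\ref{t-dicho}.}
The first statement follows from Lemma~\ref{l-ramsey} and Theorem~\ref{t-cover}. Now suppose that for every $t$, the class $\mathcal G$ contains $tK_t$ or $tK_{t,t}$. Fix~$s$. As $\mathcal G$ is hereditary, for every $m$ it contains a graph $G\in\{mK_{2s},mK_{s,s}\}$. This graph has $2sm$ vertices.

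Choose a maximal independent set $I$ of $G$ uniformly at random. The choices in different components are independent, and each vertex belongs to $I$ with probability at least $1/(2s)$. An $s$-sparse set misses a vertex of each component, so it contains $I$ with probability at most $(1-1/(2s))^m\leq e^{-m/(2s)}$. Hence at least $e^{m/(2s)}$ such sets are needed. \qed

\section{Conclusions}\label{s-con}

We proved that {\sc Weighted Independent Set}, {\sc Weighted Feedback Vertex Set} and {\sc List $3$-Colouring} are polynomial-time solvable on $\Ok$-free graphs. We also determined the hereditary classes whose independent sets can be covered by polynomially many sparse sets. Unless ${\sf P}=\NP$, Theorem~\ref{t-main} does not extend to {\sc Subset Feedback Vertex Set}. That problem is \NP-complete for split graphs~\cite{FHKPV14}, which are $\mathcal O_2$-free.

The exponents in our running times are very large, and we did not try to optimize them. Some dependence on $k$ is necessary for {\sc Independent Set} unless ${\sf FPT}={\sf W}[1]$. Indeed, a graph that is partitioned into $k$ cliques is $\mathcal O_{k+1}$-free, and deciding if it has an independent set of size $k$ is ${\sf W}[1]$-hard. Is there an algorithm with running time $f(k)\,n^{O(k)}$?

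Finally, our bicliques need not be induced. We used this to bound the clique number of a union of sparse sets. Can the independent sets of a $kK_{s,s}$-free graph be covered by polynomially many $K_{s,s}$-free induced subgraphs? An efficient construction of such a cover would give a common generalization of Corollary~\ref{c-claw} and the result of~\cite{CR26}.

\end{document}
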